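\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\G{\mathbb G}\def\A{\mathbb A}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cX{\mathcal X}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title{A mass formula for curves over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
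Serre's mass formula counts the extensions of a local field $K$, weighted by their discriminants, and the answer depends only on the residue field. We prove an analogue for curves of any genus $g\ge2$. The mass of the curves with a given reduction type is an explicit power of $q$ times a count of nodal curves over the residue field $\F_q$. This holds for all types when the residue characteristic $p$ exceeds $g$, and for many wild types at every $p$. For every type whose multiplicities are not all divisible by $p$, we express the mass as a finite count over an explicit quotient of $O_K$. Under a non-degeneracy condition we also find the action of wild inertia on $H^1$, and its distribution.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about how often a reduction type occurs. Let $K$ be a non-archimedean local field, with residue field $k=\F_q$ of characteristic $p$. Dokchitser \cite{D1} reads regular models of curves off Newton polygons, and observes that their special fibres often look the same for all $p$, even though the Galois representations do not. We give a quantitative form of this observation that needs no defining equation. For a natural measure on the curves of genus $g\ge2$ over $K$, and under the hypotheses stated below, we determine
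\begin{itemize}
\item[---] the mass of each reduction type;
\item[---] the distribution of the special fibre among curves of that type;
\item[---] the distribution of the wild inertia action and of the conductor.
\end{itemize}
The model for this is Serre's formula \cite{Ser} in relative dimension $0$,
\begin{equation}\label{serre}
 \sum_L \frac{q^{-c(L)}}{|\Aut L|}=1,\qquad c(L)=v_K(\mathrm{disc}\,L/K)-m+1,
\end{equation}
where $L$ runs over the isomorphism classes of totally ramified separable extensions of degree $m$. When $p\mid m$ the terms depend on $K$, but their sum does not.

\subsection{Mass formula}

Let $C/K$ be a smooth projective geometrically connected curve of genus $g\ge2$, with minimal regular model $\cX^{\min}$. Its \emph{discriminant exponent} is
$$
 \Delta(C)=(\text{conductor exponent of }C)+\#\{\text{components of }\cX^{\min}_{\bar k}\}-1;
$$
this is the valuation of Deligne's discriminant \cite{Sa2}. The lattice $H^0(\cX^{\min},\omega^{\otimes2})$ in the cotangent space of $\cM_g$ defines a measure $\nu$ on the $K$-analytic orbifold $\cM_g(K)$. We put
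$$
 d\mu=q^{-\Delta(C)}\,d\nu .
$$
For plane quartics that are regular over $O_K$, for instance, $\mu$ comes from Haar measure on the coefficients (Remark \ref{haar}).

The \emph{reduction type} $\tau$ of $C$ records the geometric components $\Gamma_i$ of its minimal strict normal crossings (snc) model: their multiplicities $m_i$, genera $g_i$, intersection numbers, and the Galois action on them. We attach to it
\begin{itemize}
\item the arithmetic genus $h$ of the reduced special fibre;
\item the number $b$ of components contracted in $\cX^{\min}$;
\item the integer $w=\sum_i(g_i-1-\Gamma_i^2)-(g-1)-2b$;
\item a finite set of \emph{decorated fibres} $F$. These are the nodal curves $\bigcup\Gamma_i$ over $k$, equipped with normal bundles and a leading term for the uniformiser (see \ref{defdec}).
\end{itemize}
Curves of type $\tau$ are always counted together with a labelling of their components by those of $\tau$. To forget the labelling, divide the mass of $\tau$ by $|\Aut\tau|$.

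A component is \emph{principal} if it has positive genus or meets the others in at least three points. It is \emph{deep} if $p$ divides its multiplicity and those of all its neighbours. A \emph{D-tail} is a principal component of genus $0$ and multiplicity $m$ with exactly three nodes, two of them on leaves of multiplicity $m/2$, as at either end of a fibre I$_n^*$.

\begin{theorem}[\ref{main}+\ref{dtail}+\ref{largep}]\label{thmA}
Suppose that every deep principal component of $\tau$ is a D-tail. Then for each decorated fibre $F$ of type $\tau$,
$$
 \mu\{\text{curves with decorated fibre }F\}=\frac{q^{3-3h-w}}{|\Aut F|}.
$$
In particular,
$$
 \mu(\tau)=q^{3-3h-w}\sum_F\frac1{|\Aut F|}
$$
depends only on $\tau$ and $k$. If $p>g$, the hypothesis holds for every type of genus $g$.
\end{theorem}

For example, the type of $y^2=x^5+\pi$ has mass $q^{-4}$ over every local field, including those with $p=2$ or $5$; see \S\ref{sTrees}.

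\subsection{Small primes}

For the other types the reduced fibre has to be thickened, by an amount that can be read off the intersection matrix.

\begin{theorem}[=\ref{main}]\label{thmB}
Let $p$ be arbitrary, and suppose that some $m_i$ is prime to $p$. There are an explicit cycle $Z=\sum z_i\Gamma_i$ and an explicit integer $\chi(Z)$, depending only on $\tau$ and $p$, with the following property. Every abstract thickening $X$ of a decorated fibre to order $Z$ comes from a curve over $K$, and
$$
 \mu\{\text{curves whose model restricts to $X$ along }Z\}=\frac{q^{\chi(Z)-w}}{|\Aut X|}.
$$
Hence $\mu(\tau)$ is a rational number that depends only on $\tau$ and the ring $O_K/\pi^N$, where $N=\max_i\lceil z_i/m_i\rceil$.
\end{theorem}

This covers all curves that have a rational point, and all curves when $p\nmid g-1$.

\subsection{Wild inertia}

Curves with the same decorated fibre can have different conductors. A decorated fibre carries a logarithmic form $\theta$, which plays the role of $\dlog\pi$ (see \eqref{theta}). Call $F$ \emph{Morse} if $p$ is odd, some $m_i$ is prime to $p$, and the zeros of $\theta$ are isolated, simple and away from the nodes. For a closed point $P$ where $\theta$ vanishes, let $m_P$ be the multiplicity there, and let $K_P/K$ be the unramified extension with residue field $k(P)$.

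\begin{theorem}[=\ref{wild}]\label{thmC}
Let $C$ have Morse decorated fibre $F$, and let $l\ne p$. Each zero $P$ of $\theta$ gives an explicit totally ramified extension $L_P/K_P$ of degree $m_P$, and up to trivial summands wild inertia acts on $H^1(C_{\bar K},\Q_l)$ as it does on
$$
 \bigoplus\nolimits_P\Q_l[\Hom_K(L_P,\bar K)].
$$
When $C$ is distributed according to $\mu$ with $F$ fixed, its Swan conductor has the law of $\sum_P[k(P):k]\,c_P$. Here the $c_P$ are independent, and $c_P$ is distributed as $c(L)$ is in Serre's formula \eqref{serre} for $K_P$ and $m_P$.
\end{theorem}

\subsection{Applications}

The Tamagawa number of the Jacobian \cite{BL}, the Euler factor and the tame conductor \cite[App.~B]{D1}, and the existence of a $K$-point are all determined by the decorated fibre. So Theorems \ref{thmA} and \ref{thmB} show that
\begin{itemize}
\item[---] for $p>g$, the mass of the genus $g$ curves with prescribed values of these invariants is the same over $\F_q((t))$ and over every $p$-adic field with residue field $\F_q$;
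\item[---] for every $p$, a type with some $m_i$ prime to $p$ has the same mass over $\F_q((t))$ as over any such $p$-adic field of absolute ramification degree at least $N$.
\end{itemize}
We evaluate the masses of trees of projective lines in \S\ref{sTrees}, and the distribution of conductors for curves that reduce like Fermat curves in \S\ref{sFermat}.

\subsection{Remarks}

(a) In relative dimension $0$, Serre's formula was extended by Bhargava \cite{Bha}, Kedlaya \cite{Ked} and Yasuda \cite{Yas}. For elliptic curves, Cremona--Sadek \cite{CS} and Yao \cite{Yao} obtain the densities of Kodaira types from Tate's algorithm, and find the same expressions at $2$ and $3$ as at other primes. Jeong and Park \cite{JP} study local statistics of hyperelliptic curves with a Weierstrass point. Reduction types in general are classified in \cite{D2}. We know of no earlier mass formula for them.

(b) Volumes on tame stacks can be computed with twisted sectors \cite{GWZ}, which suggests another approach when $p>2g+1$. The wild version of that theory \cite{Yas} leads to sums over Galois extensions of $K$ that are hard to evaluate. As in \cite{D1}, we never pass to a field of semistable reduction.

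(c) By Saito's criterion \cite{Sa1}, a principal component of multiplicity divisible by $p$ makes the curve wild. Theorem \ref{thmA} allows such a component, provided that one of its neighbours has multiplicity prime to $p$. It applies to the type of a $\Delta_v$-regular curve \cite{D1} whenever each $v$-face has a $v$-edge $L$ with $p\nmid\delta_L$.

(d) Building a degeneration from its special fibre goes back to Winters \cite{Win}. The stack $\cA$ below is a standard device of logarithmic geometry \cite{Ol1}, and logarithmic forms on wild models were used in \cite{EHN}. The passage from counts to volumes is a variant of Weil's, on a stack that need not be smooth. The description of wild inertia by branch points is known for hyperelliptic curves \cite{DDMM}, and at the level of conductors for covers of small degree \cite{Spe}. In \S\ref{sWild} we apply it to Milnor fibres.

(e) We obtain nothing when $p$ divides every multiplicity. For the types covered by Theorem \ref{thmB} but not by Theorem \ref{thmA}, we do not evaluate the finite count, and we do not claim that it depends only on $k$.

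\subsection{Notation}\ \par\smallskip

\begin{tabular}{ll}
$O_K$, $\pi$, $G_k$ & ring of integers, a fixed uniformiser, $\mathrm{Gal}(\bar k/k)$\\
$Y$, $R$ & the cycles $\sum m_i\Gamma_i$ and $\sum\Gamma_i$\\
$\kappa$ & canonical class: $\kappa\cdot\Gamma_i=2g_i-2-\Gamma_i^2$ and $\kappa\cdot Y=2g-2$\\
$n_i$ & number of nodes on $\Gamma_i$, so that $(\kappa+R)\cdot\Gamma_i=2g_i-2+n_i$\\
leaf & a component with $g_i=0$ and $n_i=1$\\
$d$ & $\gcd_i m_i$; it divides $g-1$, by adjunction for $Y/d$\\
$\chi(Q)$ & $\sum(-1)^j\,\mathrm{length}\,H^j(\cX,Q)$, for $Q$ supported on the special fibre
\end{tabular}

\section{Setup and main theorem}\label{sSetup}

\begin{definition}[Measures]\label{defmeas}
Let $\cX$ be a model of $C$, and $G$ a bounded coherent complex on $\cX$ whose generic fibre is the tangent sheaf $T_C$. Write $\vol_G$ for the Haar measure on $H^1(C,T_C)$ that gives the image of $H^1(\cX,G)$ the volume $\prod_j|H^j(\cX,G)_{\rm tors}|^{(-1)^j}$. If $G\to G'$ is the identity on $C$ and has cone $Q$, the long exact sequence gives
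\begin{equation}\label{cone}
 \vol_{G'}=q^{\chi(Q)}\vol_G .
\end{equation}
A neighbourhood of $C$ in $\cM_g(K)$ is $B/\Aut C$, where $B$ is a ball in the deformation space. So a locally constant family of Haar measures on the tangent spaces defines a measure on $\cM_g(K)$: integrate over $B$ and divide by $|\Aut C|$. The measure $\nu$ comes from $G=\omega^{-1}$ on $\cX^{\min}$.%
\footnote{Here $H^1(G)$ is free and dual to $H^0(\omega^{\otimes 2})$, because $\omega^{-1}$ has no non-zero section on the special fibre. Indeed, let $A$ be the largest subcycle on which such a section vanishes, and $B$ the complementary cycle. Then $0\le(-\kappa-A)\cdot B=B^2-\kappa\cdot B$, which is impossible as $\kappa$ is nef and $g\ge2$.}
Its local constancy, where we use it, is shown in \S\ref{sVol}.
\end{definition}

\begin{definition}[Types]
A \emph{type} is a finite $G_k$-set $I$ with invariant integers $m_i\ge1$, $g_i\ge0$ and $\Gamma_i\cdot\Gamma_j$. The intersection matrix is symmetric, non-negative off the diagonal, has a connected graph, and satisfies $Y\cdot\Gamma_i=0$. It is therefore negative definite on each proper subset of $I$. All our types are \emph{minimal}: no component with $g_i=0$ and $\Gamma_i^2=-1$ is a leaf, or has $n_i=2$ and two distinct neighbours. A curve of genus $g\ge2$ has exactly one snc model of minimal type.
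\end{definition}

From now on we fix a type $\tau$ of genus $g\ge2$ with $p\nmid d$. Let $\A^I$ and $\G_m^I$ be the unramified forms over $O_K$ given by the $G_k$-set $I$. Write $x^m=\prod x_i^{m_i}$, and set
$$
 \cA=\bigl[\{(x,v)\in\A^I\times\G_m:\ x^m=\pi v\}\,/\,\G_m^I\bigr],\qquad t\cdot(x,v)=(tx,t^mv).
$$
Up to unramified descent, a morphism to $\cA$ consists of line bundles $L_i$ with sections $s_i$, and a nowhere vanishing section $v$ of $\bigotimes L_i^{m_i}$ with $s^m=\pi v$. The stack $\cA$ is regular and flat over $O_K$, and its generic fibre is $\Spec K$. A labelled snc model of type $\tau$ has a canonical flat morphism to $\cA$, given by $L_i=\cO(\Gamma_i)$.

For an invariant cycle $Z=\sum z_i\Gamma_i$, let $\cA_Z\subset\cA$ be the substack $x^z=0$, and write $\cO(Z)=\bigotimes L_i^{z_i}$. Thus $\cA_{nY}=\cA\otimes O_K/\pi^n$, and $\cA_R$ depends only on $k$.

\begin{definition}[Decorated fibres, truncated models]\label{defdec}
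A \emph{decorated fibre} is a projective curve $F/k$ with a flat morphism to $\cA_R$, such that over $\bar k$
\begin{enumerate}
\item the subschemes $\Gamma_i=\{s_i=0\}$ are smooth connected curves of genus $g_i$, meeting transversally in $\Gamma_i\cdot\Gamma_j$ points, with no triple points;
\item the line bundle $\cO(Y/d)$ has order exactly $d$.
\end{enumerate}
For $Z\ge R$, a \emph{$Z$-model} is a proper $O_K$-scheme with a flat morphism to $\cA_Z$ whose restriction to $\cA_R$ is a decorated fibre. Isomorphisms are taken over $\cA_Z$.
\end{definition}

Concretely, a decorated fibre is a labelled nodal curve with a line bundle $N_i=L_i|_{\Gamma_i}$ on each component, isomorphisms $N_i|_P\cong T_P\Gamma_j$ at the points $P\in\Gamma_i\cap\Gamma_j$ (these glue $L_i$), and a trivialisation $v$. Condition (2) is empty when $d=1$.

\begin{definition}[Admissible cycles]\label{defadm}
An invariant $\Q$-cycle $\Xi\ge R$ is \emph{admissible} if $(\kappa+\Xi)\cdot\Gamma\le0$ for every deep component $\Gamma$.
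\end{definition}

Admissible cycles exist. As $p\nmid d$, the deep components form a proper subset of $I$. So there is a unique $\Q$-cycle $\beta$ supported on them with $\beta\cdot\Gamma_i=-\max(0,2g_i-2+n_i)$ for all deep $\Gamma_i$. It is effective by negative definiteness, and $R+\beta$ is admissible. Put
$$
 \chi(Z)=-\tfrac12Z\cdot(Z+\kappa)-Z\cdot(\kappa+R).
$$
Then $\chi(R)=3-3h$ and $\chi(Z+nY)=\chi(Z)-n(3g-3)$.

\begin{theorem}[Equidistribution]\label{main}
Let $\Xi$ be admissible and $Z=\lfloor\Xi\rfloor$. For every $Z$-model $X$, the labelled curves of type $\tau$ whose minimal snc model restricts to $X$ over $\cA_Z$ have mass
$$
 q^{\chi(Z)-w}/|\Aut X|.
$$
There are finitely many $Z$-models, and if $Z\le NY$ then $\mu(\tau)$ depends only on $\tau$ and $O_K/\pi^N$.
\end{theorem}

In \S\ref{sThick} we show that these numbers define a measure on models. In \S\ref{sVol} we identify that measure with $\mu$.

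\section{Thickening the special fibre}\label{sThick}

\subsection{The tangent complex}
Let $\cB=[\A^I/\G_m^I]$, and let $\cB_R$ be the locus $\prod x_i=0$ in its special fibre. Then $\cA_R\to\cB_R$ is a $\G_m$-torsor. For a decorated fibre $F$, the morphism $F\to\cB_R$ is flat with smooth fibres, and $E=\Omega^1_{F/\cB_R}$ has rank $2$. After trivialising the $L_i$ locally, $E$ has the basis $\dlog s_i,\dlog s_j$ at a node, and the basis $\dlog s_i,dy$ at any other point of $\Gamma_i$, where $y$ is a coordinate on $\Gamma_i$. So $E|_{\Gamma_i}$ is an extension of $\cO$ by $\omega_{\Gamma_i}(\text{nodes})$, and has degree $(\kappa+R)\cdot\Gamma_i$.

It follows that $F\to\cA_R$ is a local complete intersection (lci) morphism. Its cotangent complex is $[\cO\to E]$, where $1$ maps, up to sign, to
\begin{equation}\label{theta}
 \theta=\sum m_i\dlog s_i-\dlog v.
\end{equation}
All flat thickenings of $F$ over $\cA_Z$ or $\cA$ are then lci as well. We write $T$ for the dual of their relative cotangent complex. It is perfect, lies in degrees $0$ and $1$, commutes with restriction, and
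$$
 T|_F=[E^\vee\xrightarrow{\ \theta\ }\cO].
$$
On $\Gamma_i$ the coefficient of $\dlog s_i$ in $\theta$ is $m_i$, and at a node $\theta$ takes the value $(m_i,m_j)$. Hence \emph{$\theta$ can vanish identically only on deep components.} Also, by Riemann--Roch,
\begin{equation}\label{RR}
 \chi(\Gamma_i,T(-Z))=1-g_i-Z\cdot\Gamma_i-(\kappa+R)\cdot\Gamma_i=\chi(Z+\Gamma_i)-\chi(Z).
\end{equation}

\subsection{Vanishing of obstructions}
Fix an admissible $\Xi$, and for $t\ge0$ put $Z_t=\lfloor\Xi+tY\rfloor$. These cycles are invariant, they jump by reduced cycles, and $Z_n=Z+nY$ for integers $n$. The rounding argument below is of the kind used for Kawamata--Viehweg vanishing on surfaces.

\begin{lemma}\label{vanish}
For every decorated fibre, every $t\ge0$ and every reduced cycle $D$, we have $H^2(D,T(-Z_t))=0$.
\end{lemma}

\begin{proof}
Work over $\bar k$, and use induction on $D$. For $\Gamma\le D$ there is an exact sequence
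$$
 0\to\cO_\Gamma(\Gamma-D)\to\cO_D\to\cO_{D-\Gamma}\to0.
$$
So it is enough to find one $\Gamma\le D$ with $H^2(\Gamma,T\otimes M)=0$, where $M=\cO_\Gamma(\Gamma-D-Z_t)$. This group is $H^1(\Gamma,\mathrm{coker}(\theta)\otimes M)$. If $D$ has a component that is not deep, take that one; the cokernel has finite support on it.

Otherwise write $Z_t=\Xi+tY-B'-B''$, where $B'$ and $B''$ have coefficients in $[0,1)$, $B'$ is supported on $D$, and $B''$ has no component in $D$. Then $D'=D-B'$ is effective with the same support as $D$, and
$$
 (\kappa+Z_t+D)\cdot D'=(\kappa+\Xi)\cdot D'+D'^2-B''\cdot D'<0.
$$
Hence $(\kappa+Z_t+D)\cdot\Gamma<0$ for some $\Gamma\le D$. For this component $H^1(\Gamma,M)=0$ by duality, and our group is a quotient of it.
\end{proof}

\begin{proposition}\label{count}
Let $Z_{t'}=Z_t+D$ be the cycle following $Z_t$, and let $X$ be a $Z_t$-model. The isomorphism classes of $Z_{t'}$-models $X'$ that restrict to $X$ form a non-empty finite set, and
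$$
 \sum_{X'}\frac{q^{\chi(Z_{t'})}}{|\Aut X'|}=\frac{q^{\chi(Z_t)}}{|\Aut X|}.
$$
\end{proposition}

\begin{proof}
Since $D\le Z_t$, the ideal of $\cA_{Z_t}$ in $\cA_{Z_{t'}}$ has square zero. It pulls back to $\cO_D(-Z_t)$. Put $H^j=H^j(D,T(-Z_t))$. By the deformation theory of flat representable morphisms \cite[Thm.~1.4]{Ol2}, the obstruction to lifting $X$ lies in $H^2$, the lifts form a torsor under $H^1$ if they exist, and each lift has automorphism group $H^0$. By Lemma \ref{vanish}, $H^2=0$. Therefore
$$
 \sum_{X'}\frac1{|\Aut X'|}=\frac{|H^1|}{|H^0|\,|\Aut X|},
$$
and $|H^1|/|H^0|=q^{\chi(Z_t)-\chi(Z_{t'})}$ by \eqref{RR}.
\end{proof}

\subsection{The limit}
As $k$ is finite, there are finitely many decorated fibres, and they have finite automorphism groups. By deformation theory the same holds for models at any finite level. Let $\Omega$ be the set of isomorphism classes of proper $O_K$-schemes $\cX$, flat over $\cA$, whose restriction to $\cA_R$ is a decorated fibre. By Grothendieck's existence theorem and the finiteness of the sets of isomorphisms, $\Omega$ is the inverse limit of the sets of $Z_t$-models. Write
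$$
 B_t(\cX)=\{\cX'\in\Omega:\ \cX'_{Z_t}\cong\cX_{Z_t}\}.
$$
By Proposition \ref{count}, every $Z_t$-model lifts to $\Omega$, and there is a unique measure $\rho$ on $\Omega$ with
\begin{equation}\label{rho}
 \rho(B_t(\cX))=q^{\chi(Z_t)}/|\Aut\cX_{Z_t}|.
\end{equation}
For $\cX\in\Omega$, Lemma \ref{vanish} for $0\le t<1$ gives $H^2(Y,T(-Z))=0$. By Nakayama's lemma,
\begin{equation}\label{H2}
 H^2(\cX,T(-Z))=0.
\end{equation}

\begin{lemma}\label{generic}
Every $\cX\in\Omega$ is regular, with geometrically reduced and geometrically connected generic fibre. The subset $\Omega^\circ$ where this fibre is smooth is the set of labelled curves of type $\tau$.
\end{lemma}

\begin{proof}
Drop condition \ref{defdec}(2) for the moment. By flatness the $\Gamma_i$ are Cartier divisors on $\cX$. They are regular, so $\cX$ is regular, with snc special fibre $Y$. Since $p\nmid d$, the form $\theta$ is non-zero somewhere, and $\cX\to\cA$ is smooth there. So the regular irreducible curve $\cX_K$ is generically smooth, hence geometrically reduced.

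It remains to show that \ref{defdec}(2) is equivalent to geometric connectedness. Over the completed maximal unramified extension, $H^0(\cX,\cO)$ is a totally ramified extension of the base, of some degree $e\mid d$. As $p\nmid d$, we have $e>1$ exactly when $\pi$ is an $r$th power on $\cX$ for some prime $r\mid d$. This says that the \'etale $\mu_r$-torsor given by $\cO(Y/r)$ and $v$ is trivial. By proper base change, that happens if and only if $\cO(Y/r)$ is trivial on $F_{\bar k}$.
\end{proof}

\section{Volumes}\label{sVol}

Let $\lambda$ be the measure on $\Omega^\circ$ defined by the Haar measures $\vol_T$. The discriminant enters only through the following comparison.

\begin{proposition}\label{compare}
On curves of type $\tau$, we have $\mu=q^{-w}\lambda$.
\end{proposition}

\begin{proof}
Let $\cX\in\Omega^\circ$, and let $T_\cX$ be the derived dual of $\Omega^1_{\cX/O_K}$. Write $Q$ for the cone of the canonical map $\Omega^1_{\cX/O_K}\to\omega_\cX$. Bloch's conductor formula \cite{Bl1,Bl2} says that $\chi(Q)$ is the Euler characteristic of the geometric special fibre, minus that of the geometric generic fibre, plus the Swan conductor of $H^1(C_{\bar K},\Q_l)$. The inertia invariants of this representation are $H^1(\cX_{\bar k},\Q_l)$, so
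$$
 \chi(Q)=\Delta(C)+b .
$$
The canonical map is an isomorphism on determinants, so the $1$-cycle of $Q$ is zero, and twisting $Q$ by a line bundle does not change $\chi$. By duality, $\chi(Q^\vee)=\chi(Q)$. The map $\omega_\cX^{-1}\to T_\cX$ has cone $Q^\vee[1]$, and \eqref{cone} gives
$$
 \vol_{T_\cX}=q^{-\Delta(C)-b}\vol_{\omega_\cX^{-1}}.
$$
Blowing up a point, with exceptional curve $\Gamma$, replaces $\omega^{-1}$ by a subsheaf of its pullback with quotient $\cO_\Gamma$. So $\nu$ is defined by $q^b\vol_{\omega_\cX^{-1}}$, and $\mu$ by $q^{2b}\vol_{T_\cX}$.

The cone of $T\to T_\cX$ is the pullback of the tangent complex of $\cA/O_K$. Now $\cA$ is the fibre over $\pi$ of the flat map $x^m\colon\cB\to[\A^1/\G_m]$. The tangent complex of $[\A^1/\G_m]$, pulled back by the map given by an effective Cartier divisor $D$, is $\cO_D(D)$. Hence the cone has Euler characteristic
$$
 \sum_i\chi(\cO_{\Gamma_i}(\Gamma_i))-\chi(\cO_Y(Y))=\sum_i(\Gamma_i^2+1-g_i)+g-1=-w-2b.
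$$
Apply \eqref{cone} once more.
\end{proof}

\begin{remark}\label{haar}
The same argument shows that $\mu$ is defined by $\vol_{T_{\cX^{\min}}}$. If $\cX^{\min}$ is a plane quartic, then $R\Gamma(T_{\cX^{\min}})=[\mathfrak{pgl}_3\to H^0(\cX^{\min},\cO(4))]$. So on such curves $\mu$ is the usual measure on equations up to scaling, divided by that of $\mathrm{PGL}_3(O_K)$.
\end{remark}

\subsection{Charts}
Let $\cM$ be the stack over $O_K$ of flat proper finitely presented curves $X/S$ with a flat lci morphism $X\to\cA\times S$. It is open in a Hom-stack over the stack of curves. So it is algebraic and locally of finite type, with separated diagonal of finite type \cite{HR,St}. Its generic fibre is the stack of lci curves.

Every $k$-point of $\cM$ lifts to a smooth affine chart $V\to\cM$ \cite[Thm.~6.3]{LMB}. Let $r$ be its relative dimension, and put $e=3g-3+r$. For $y\in\cM(O_K)$, the fibre $V_y=V\times_{\cM,y}\Spec O_K$ is smooth over $O_K$. Hence each point of $V_y(O_K/\pi^n)$ lifts to a set of volume $q^{-nr}$ in $V_y(O_K)$.

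\begin{proposition}\label{local}
If $\cX\in\Omega^\circ$, then for all large integers $n$ we have $B_n(\cX)\subset\Omega^\circ$ and $\lambda(B_n(\cX))=\rho(B_n(\cX))$.
\end{proposition}

\begin{proof}
Choose a chart $V$ and a point $a\in V(O_K)$ mapping to $\cX$. Let $A_n\subset V(O_K)$ be the class of $a$ modulo $\pi^n$. For large $n$, all of $A_n$ maps to $\Omega^\circ$. Every element of $B_n(\cX)$ comes from $A_n$, since the $V_y$ are smooth. This gives the first claim. For the second, we compute one integral in two ways.

\emph{Step 1. The measure on $A_n$.} Near $a$, the set $V(K)$ is a manifold of dimension $e$. Its tangent lattice $\Lambda=\Hom(a^*\Omega^1_{V/O_K},O_K)$ sits in an exact sequence
$$
 0\to\Lambda_0\to\Lambda\to H^1(\cX,T)\to0,
$$
where $\Lambda_0$ is the tangent lattice of $V/\cM$; note that $H^0(\cX,T)=0$. Give $A_n$ the product of $\vol_T$ and the measure along the fibres. This density is locally constant, because it comes from a line bundle on $V$, built from $\det R\Gamma(T)$ and $\det\Omega^1_{V/\cM}$. By Definition \ref{defmeas}, $\Lambda$ has volume $|H^2(\cX,T)|$.

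Embed $V$ in affine space. Near $a$, the set $V(K)$ is the graph over $\Lambda\otimes K$ of an analytic function that vanishes to second order. So for large $n$, the points $a'\in A_n$ are parametrised by $\xi\in\Lambda$, with
$$
 a'\equiv a+\pi^n\xi\mod\pi^{n+N},
$$
where $N$ is fixed with $Z\le NY$. The measure on $A_n$ is uniform in $\xi$, and
$$
 \vol(A_n)=q^{-ne}\,|H^2(\cX,T)|.
$$

\emph{Step 2. First computation.} For $a'\in A_n$, the models $\cX_{a'}$ and $\cX$ are identified modulo $\pi^n$. Let $\psi(a')$ be the number of extensions of this identification to level $Z+nY$. For $n\ge N$ this is a square-zero thickening, with ideal $\cO_Z$. Base change along $O_K[\epsilon]/(\epsilon^2)\to O_K/\pi^{n+N}$, $\epsilon\mapsto\pi^n$, shows that the two lifts differ by the image of $\xi$ under
$$
 \Lambda\to H^1(\cX,T)\to H^1(Z,T).
$$
So $\psi(a')=|H^0(Z,T)|$ if this image is zero, and $\psi(a')=0$ otherwise. By \eqref{H2}, the displayed map is onto and $H^2(\cX,T)=H^2(Z,T)$. Using \eqref{RR},
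$$
 \int_{A_n}\psi=q^{-ne}\,\frac{|H^0(Z,T)|\,|H^2(Z,T)|}{|H^1(Z,T)|}=q^{\chi(Z)-ne}.
$$

\emph{Step 3. Second computation.} Apply Fubini's theorem to the smooth map from $V_K$ to $\cM_g$, defined near $a$. Over a curve $C'$, the relevant part of the fibre lies in the disjoint union of the sets $V_y(O_K)$, where $y$ runs over the labellings of the minimal snc model of $C'$. The points of $V_y(O_K/\pi^n)$ above $a$ are the isomorphisms $y_{nY}\cong\cX_{nY}$. Each accounts for volume $q^{-nr}$, and $\psi$ counts its extensions to level $Z_n$. So the integral over $V_y(O_K)$ is $q^{-nr}|\Isom(y_{Z_n},\cX_{Z_n})|$, and
$$
 \int_{A_n}\psi=q^{-nr}\,|\Aut\cX_{Z_n}|\ \lambda(B_n(\cX)).
$$
Since $\chi(Z)-n(3g-3)=\chi(Z_n)$, comparing the two results gives the value in \eqref{rho}.
\end{proof}

When $K$ has characteristic $p$, a regular curve need not be smooth. Such curves are the analogue of inseparable Eisenstein polynomials, and they do not contribute.

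\begin{lemma}\label{null}
$\rho(\Omega\setminus\Omega^\circ)=0$.
\end{lemma}

\begin{proof}
Fix one of the finitely many $Y$-models, and lift it to a point $\bar a\in V(k)$ of a chart. Let $S\subset\Omega\setminus\Omega^\circ$ consist of the elements with this reduction, and let $U\subset V(O_K)$ be the residue class of $\bar a$. The stack of geometrically reduced lci curves is smooth, and smooth curves are dense in it \cite[Moduli of Curves]{St}. So by Lemma \ref{generic}, $U$ is a compact manifold of dimension $e$, and the preimage $U'$ of $S$ is closed of measure zero. Hence $U'$ meets $o(q^{ne})$ classes modulo $\pi^n$.

For $y\in S$, there are at least $q^{(n-1)r}$ points of $V_y(O_K/\pi^n)$ above $\bar a$, and they all lift to $O_K$. So at least $q^{(n-1)r}/|\Aut y_{nY}|$ of the classes meeting $U'$ give the model $y_{nY}$. Summing over the distinct truncations of elements of $S$,
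$$
 \sum\frac1{|\Aut y_{nY}|}=o(q^{n(3g-3)}).
$$
Passing from level $nY$ to level $Z+nY$ multiplies each term by at most $|H^1(Z,T)|$. This is bounded independently of $n$ and $y$, as one sees by filtering $\cO_Z$ by line bundles on components. Thus $\rho(S)\le q^{\chi(Z_n)}\,o(q^{n(3g-3)})=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Any two sets $B_n(\cX)$ are nested or disjoint. So every open subset of $\Omega^\circ$ is a countable disjoint union of sets to which Proposition \ref{local} applies, and $\lambda=\rho$ on it. The formula now follows from \eqref{rho} with $t=0$, Lemma \ref{null} and Proposition \ref{compare}. If $Z\le NY$, then $\cA_Z$ depends only on $O_K/\pi^N$ and the class of $\pi$. As $\mu(\tau)$ does not depend on the choice of $\pi$, the last claim follows.
\end{proof}

\section{Reduced fibres}\label{sRed}

To deduce Theorem \ref{thmA}, we need an admissible cycle with $\lfloor\Xi\rfloor=R$. The non-principal components form chains. An \emph{inner} chain, possibly empty, has principal components at both ends. An \emph{outer} chain ends in a leaf. The gcd of two consecutive multiplicities is constant along a chain $\gamma$, and we denote it by $d_\gamma$.

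By minimality, the self-intersections are at most $-2$ on outer chains and on inner chains with distinct ends. In particular, the multiplicities strictly decrease along an outer chain, starting from the principal component and ending at $d_\gamma$.

For a principal component $\Gamma_i$, let $d_i$ be the gcd of $m_i$ and the multiplicities of its neighbours. Thus $\Gamma_i$ is deep if and only if $p\mid d_i$. Put
$$
 \epsilon_i=m_i(2g_i-2+n_i)-\sum_{\gamma\text{ outer at }\Gamma_i}d_\gamma ,
 \qquad\text{so that}\qquad \sum_{i\text{ principal}}\epsilon_i=(\kappa+R)\cdot Y=2g-2.
$$
The number $\epsilon_i/m_i$ is $2g_i-2$, plus $1$ for each end of an inner chain, plus $1-d_\gamma/m_i\ge\frac12$ for each outer chain. If there is no inner chain, then $\epsilon_i=2g-2$. It follows that $\epsilon_i\ge0$, with equality exactly for D-tails.

\begin{proposition}\label{dtail}
If every deep principal component is a D-tail, then $p\nmid d$, and there is an admissible $\Xi$ with $\lfloor\Xi\rfloor=R$.
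\end{proposition}

\begin{proof}
Some $\epsilon_i$ is positive. That component is not deep, so $p\nmid d$.

Let $\Gamma_0$ be a D-tail. The multiplicity of its third neighbour is divisible by its own, so $\Gamma_0^2\le-2$ and the third chain is inner. Write this chain, with its ends, as $\Gamma_0,\Gamma_1,\dots,\Gamma_u$. Since $g\ge2$, the component $\Gamma_u$ is not a D-tail, so it is not deep. Put $\beta_j=(u-j)/(u+1)$, and let $\Xi$ be $R$ plus the sum of the cycles $\sum_j\beta_j\Gamma_j$ over all D-tails. Then $\lfloor\Xi\rfloor=R$. The degree of $\kappa+\Xi$ is at most
$$
 1-2\beta_0+\beta_1=0\ \text{ on }\Gamma_0,\qquad
 \beta_{j-1}-2\beta_j+\beta_{j+1}=0\ \text{ on }\Gamma_j\ (0<j<u),
$$
and it equals $\beta_0-1<0$ on the two leaves. The remaining deep components are not principal, and on them the degree is $n_i-2\le0$.
\end{proof}

\begin{proposition}\label{largep}
If $p>g$, then in any type of genus $g$ every deep principal component is a D-tail.
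\end{proposition}

\begin{proof}
Here $p$ is odd, and $p\nmid d$ because $d\mid g-1$. Dividing all multiplicities by $d$ does not increase the genus or change the deep components. So assume $d=1$. We build the graph that a tame stable reduction could have.

Let $\Gamma_i$ be principal. The numbers $m_j/d_i$, one for each node $\Gamma_i\cap\Gamma_j$, generate $\Z/(m_i/d_i)$ and sum to zero in it. So a topological surface of genus $g_i$ has a connected cyclic cover with these local monodromies. By Riemann--Hurwitz, its genus $\tilde g_i$ satisfies
$$
 \epsilon_i=d_i(2\tilde g_i-2)+\sum d_\gamma,
$$
where the sum is over the ends of inner chains at $\Gamma_i$.

Take a vertex of genus $\tilde g_i$ for each element of $\Z/d_i$. For each inner chain $\gamma$ from $\Gamma_i$ to $\Gamma_j$ and each $a\in\Z/d_\gamma$, join $a\bmod d_i$ to $a\bmod d_j$. The group $\Z$ acts on this graph by translation. The vertices $0\in\Z/d_i$ lie in one connected component, which is therefore stable under every $d_i\Z$. As $\gcd d_i=1$, the graph is connected.

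At a vertex above $\Gamma_i$, the valency plus $2\tilde g_i-2$ equals $\epsilon_i/d_i$. So the graph has genus $g$. The vertices above D-tails have genus $0$ and valency $2$, and suppressing them leaves a stable graph. If $p\mid d_i$ for one of the remaining $i$, some translation permutes the vertices with order $p$. Then $g\ge p$ by Lemma \ref{graph}, a contradiction.
\end{proof}

Since $\chi(R)=3-3h$, Theorem \ref{thmA} follows.

\section{Wild inertia}\label{sWild}

Let $F$ be Morse. At every node one of the two multiplicities is prime to $p$, so there are no deep components, and we take $\Xi=R$. Let $P$ be a zero of $\theta$. Write $m=m_P$, which is divisible by $p$, and let $O_P$ be the ring of integers of $K_P$.

Fix a coordinate $y$ on $F$ at $P$ and a local trivialisation of the normal bundle. Then $v$ becomes a unit $\bar v\in k(P)[[y]]$ with $\bar v'(0)=0$ and $\bar v''(0)\ne0$. For a model $\cX$ whose decorated fibre is identified with $F$,
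\begin{equation}\label{germ}
 \hat\cO_{\cX,P}\cong O_P[[x,y]]/(x^m-\pi v(x,y)),\qquad v\equiv\bar v\mod(\pi,x).
\end{equation}
By Hensel's lemma there is a unique $\eta$ in the maximal ideal of $O_P[[x]]$ with $v_y(x,\eta)=0$. Put
$$
 v_0(x)=v(x,\eta(x)),\qquad L_P=\mathrm{Frac}\ O_P[[x]]/(x^m-\pi v_0(x)).
$$
This is a totally ramified extension of $K_P$ of degree $m$.

\begin{theorem}\label{wild}
Let $F$ be Morse.
\begin{enumerate}
\item For every curve $C$ with decorated fibre $F$, the wild inertia representations $H^1(C_{\bar K},\Q_l)$ and $\bigoplus_P\Q_l[\Hom_K(L_P,\bar K)]$ agree up to trivial summands.
\item Choose $C$ at random according to $\mu$, with a uniformly random identification of its decorated fibre with $F$. Then the rings \eqref{germ} are independent, and each is distributed as it is for Haar-random $v\equiv\bar v$.
\item The Swan conductor has the law given in Theorem \ref{thmC}.
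\end{enumerate}
\end{theorem}

\begin{proof}
(1) As $p$ is odd, we can change $y$ so that $v=v_0(x)+cy^2$ with $c\in O_P^\times$. Smoothness of $C$ then forces $L_P/K$ to be separable.

Consider the nearby cycles with coefficients in $\F_2$. Where $\theta\ne0$ the model is log smooth, and wild inertia acts trivially on them \cite{Nak}. At a geometric point above $P$, their stalk is the cohomology of the analytic Milnor fibre $M$ \cite[Cor.~3.5]{Ber}. This is a double cover $f\colon M\to U$ of
$$
 U=\{x:\ |x^m/\pi-v_0(0)|<1\},
$$
branched at the set $\Sigma$ of roots of $x^m-\pi v_0(x)$. The space $U$ is a finite disjoint union of open discs, each preserved by wild inertia. With $j\colon U\setminus\Sigma\to U$ the inclusion, there is an exact sequence
$$
 0\to\F_2\to f_*\F_2\to j_!\F_2\to0.
$$
So $R\Gamma(M,\F_2)=-\F_2[\Sigma]$ in the Grothendieck group of wild inertia modules, modulo trivial ones. Wild inertia acts through groups of odd order, so taking the non-trivial part of a module is exact. Summing over the geometric points proves the claim for $\F_2$. It follows for $\Q_2$ by Brauer characters, and for all $l\ne p$ because the traces of inertia on $H^1$ are independent of $l$ \cite[IX, 4.3]{SGA}.

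(2) A \emph{germ of level $z$} at $P$ is a ring \eqref{germ} taken modulo $x^z$, with its map to $\cA$ and its identification with the germ of $F$ modulo $x$. Its lifts to level $z+1$ are given by $v+x^z\phi(y)$. Up to isomorphism of lifts, they form a torsor under $k(P)[[y]]/(\bar v')=k(P)$. This is the stalk at $P$ of the cohomology sheaf $\mathcal H^1$ of $T|_F$, suitably twisted.

Consider one step $Z_t\to Z_t+D$, and put $G=T(-Z_t)|_D$. By the proof of Proposition \ref{count}, the lift of a given $Z_t$-model is uniformly distributed in a torsor under $H^1(D,G)$. Restriction to germs is equivariant for the map
$$
 H^1(D,G)\to H^0(D,\mathcal H^1G)=\bigoplus_{P\in D}(\mathcal H^1G)_P.
$$
This map is onto, because $H^2(D,\mathcal H^0G)=0$. So at each step the germs at the points of $D$ lift uniformly and independently, whatever happened before.

A Haar-random $v$ follows the same rule. Indeed, let $J_z$ be the ideal generated by the $\pi^ax^{a'}$ with $am+a'\ge z$. The germ of level $z$ depends only on $v$ modulo $J_z$, and $J_z/J_{z+1}$ surjects onto $x^zk(P)[[y]]$. Hence the two joint laws agree at every level. Complete local rings with finite residue field that are isomorphic at every level are isomorphic, by compactness. This proves (2).

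(3) By (1), the Swan conductor is $\sum_P[k(P):k]\,c(L_P)$. Adding a function of $x$ to $v$ adds it to $v_0$. So if $v$ is Haar-random, then $v_0$ is Haar-random in $\bar v(0)+(\pi,x)$.

Let $x^m-\pi a(x)$ be the Weierstrass polynomial of $x^m-\pi v_0$. Fix the coefficients of $v_0$ in degrees $\ge m$. The map from the lower coefficients to $a$ is the identity plus $\pi$ times a $1$-Lipschitz map, so it is an isometry. We therefore get a Haar-random Eisenstein polynomial with prescribed constant term modulo $\pi^2$. As $c(L_P)$ depends only on the valuations of its coefficients, this prescription does not affect the law of $c(L_P)$. Finally, a Haar-random Eisenstein polynomial defines $L$ with probability $|k(P)|^{-c(L)}/|\Aut L|$, by \cite{Ser}.
\end{proof}

\section{Example: Trees of projective lines}\label{sTrees}

\begin{proposition}\label{trees}
Let $\tau$ satisfy the hypothesis of Theorem \ref{thmA}. Suppose that $d=1$, all $g_i=0$, $G_k$ acts trivially, and the dual graph is a tree with $\ell$ leaves and $s$ principal components. Then
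$$
 \mu(\tau)=q^{3-\ell-w}\,(q-1)^{s-1}\prod_{i\text{ principal}}\ \prod_{j=2}^{n_i-2}(q-j).
$$
\end{proposition}

\begin{proof}
We count decorated fibres, weighted by automorphisms. A line with $n$ ordered points contributes $\prod_{j=2}^{n-2}(q-j)$ if $n\ge3$, $1/(q-1)$ if $n=2$, and $1/(q(q-1))$ if $n=1$. Each $N_i$ is determined by its degree and contributes $1/(q-1)$. Each of the $|I|-1$ nodes contributes $(q-1)^2$ gluings. On a tree $\bigotimes L_i^{m_i}$ is trivial, so there are $q-1$ choices of $v$. Multiply these together, and use $h=0$.
\end{proof}

\begin{example}
By \cite[Thm.~1.1]{D1}, for every $p$ the curve $y^2=x^5+\pi$ has one principal component, of multiplicity $10$, with outer chains $(5)$, $(4,2)$ and $(1)$. It is not deep. The self-intersections are $-1,-2,-3,-2,-10$, and $b=4$. So $w=13-1-8=4$, and $\mu(\tau)=q^{-4}$.
\end{example}

\begin{example}
The curve $y^2+\pi x^3y+x^3+\pi^5=0$ from the introduction of \cite{D1} has principal components of multiplicities $6$ and $3$, joined by the chain $(5,4,3,2,1)$. The first has outer chains $(3)$ and $(4,2)$, and the second has two outer chains $(1)$. Neither is deep. Here $b=1$, $w=16-1-2=13$, $\ell=4$ and $s=2$. Over every local field,
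$$
 \mu(\tau)=(q-1)/q^{14}.
$$
Without the labelling, the mass is half of this.
\end{example}

\section{Example: Fermat curves}\label{sFermat}

Let $p\ge5$, and suppose that $f(y)=\frac1p((1-y)^p+y^p-1)$ is square-free modulo $p$, as it is for $p=5$. By \cite[\S10]{D1}, the Fermat curve of exponent $p$ over $\Q_p$ then has a line of multiplicity $p$ with $p$ outer chains $(p-1,\dots,1)$. Away from the chains, its equation has the form
$$
 x^p=-p\,(f(y)+x\,(\cdots)).
$$
So $\theta=-\dlog f$ on that line. It has simple zeros at $y=2,\dots,p-1$ and no others, and the decorated fibre $F$ is Morse.

Let $C/\Q_p$ be any curve with decorated fibre $F$. By Theorem \ref{wild}(1), wild inertia acts without invariants on a subspace of $H^1$ of dimension $(p-2)(p-1)=2g$, that is, on all of it. By Theorem \ref{wild}(3), the conductor exponent of a random such curve has the law of
$$
 (p-1)(p-2)+c_2+\dots+c_{p-1},
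$$
where the $c_i$ are independent and
$$
 \mathrm{Prob}(c_i=j)=(p-1)p^{-j}\quad(1\le j<p),\qquad \mathrm{Prob}(c_i=p)=p^{1-p}.
$$
Over $\F_p((t))$, the first formula holds for all $j\ge1$ prime to $p$ once the exponent $-j$ is replaced by $-j+\lfloor j/p\rfloor$, and no other values occur. So the conductor is bounded over one field and unbounded over the other, while the mass of $F$ is the same over both.

\appendix
\section{A fact about stable graphs}

A stable graph is a connected graph with a genus attached to each vertex, such that twice the genus plus the valency is at least $3$ at every vertex. Its genus is its first Betti number $b_1$ plus the sum of the genera of the vertices.

\begin{lemma}\label{graph}
If an automorphism of a stable graph of genus $g$ permutes the vertices with odd prime order $p$, then $g\ge p$.
\end{lemma}

\begin{proof}
This is clear if a vertex of positive genus is moved. So suppose that all moved vertices have genus $0$, and hence valency at least $3$. Let $u$ be their number. Let $e_1$ be the number of edges between them, and $e_2$ the number of edges joining them to fixed vertices. These three numbers are multiples of $p$, and $2e_1+e_2\ge3u$. Write $e_1+e_2-u=px$. Then
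$$
 2px\ge u+e_2\ge p+e_2,
$$
so $x\ge1$ and $e_2/p\le2x-1$.

If no vertex is fixed, then $b_1=px+1$. Otherwise, let $c$ be the number of connected components of the subgraph on the fixed vertices. Each of them meets at least $p$ of the $e_2$ edges, so $c\le2x-1$. Contracting these components, we find
$$
 b_1\ge px-c+1\ge(p-2)x+2\ge p.\qedhere
$$
\end{proof}

\end{document}
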